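# Large genus asymptotics of all ψ–κ intersection numbers and of Weil–Petersson volumes with arbitrary boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large genus asymptotics of every intersection number of ψ and κ classes on $\overline{\mathcal M}_{g,n}$. The relative error is $O(1/g)$, uniformly in $n$ and in the monomial. This gives the asymptotics of the Weil–Petersson volume $V_{g,n}(L_1,\dots,L_n)$ with no restriction on the number or the lengths of the boundaries. The case $n=1$ proves the prediction of Saad, Shenker and Stanford for an arbitrarily long boundary. The proof uses the power series inversion of Liu and Xu to turn the Witten–Kontsevich theorem into a Markov chain that removes κ classes.

## 1. Introduction

For $\mathbf d=(d_1,\dots,d_n)$ with $d_i\ge0$ and a partition $\lambda$, put
$$\langle\tau_{\mathbf d}\kappa_\lambda\rangle_g=\int_{\overline{\mathcal M}_{g,n}}\prod_i\psi_i^{d_i}\prod_j\kappa_{\lambda_j},\qquad \chi=2g-2+n .$$
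The κ classes are those of Arbarello–Cornalba. The integral vanishes unless $|\mathbf d|+|\lambda|=3g-3+n$. By Mirzakhani [Mi2], the Weil–Petersson volume is
$$V_{g,n}(\mathbf L)=\int_{\overline{\mathcal M}_{g,n}}\exp\Big(2\pi^2\kappa_1+\tfrac12\sum_i L_i^2\psi_i\Big).\tag{1}$$
The problem is to find the asymptotics of these quantities as $g\to\infty$, when all other parameters may vary with $g$.

### Previous results

* **Pure ψ classes.** Aggarwal [Ag] found the asymptotics for $n=o(\sqrt g)$. Guo, Yang and Zagier [GYZ] obtained relative error $O(1/g)$ uniformly in $n$ and in $d_i\ge1$, and also treated zero entries.
* **Cusps.** Mirzakhani and Zograf [MZ] found the asymptotics of $V_{g,n}(\mathbf 0)$ for $n=o(\sqrt g)$, up to a universal constant. The constant was recently determined by Wang et al. [W+] and by Liu and Xu [LX3]. The paper [W+] gives a complete expansion of $V_{g,n}(\mathbf 0)$, uniformly in $n$.
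* **Boundaries.** Building on [MP, AM], the paper [W+] treats fixed $n$ with $L_i=o(\sqrt g)$. It also treats any number of cusps together with a bounded number of boundaries of bounded length.
* **Coefficients.** The paper [LX2] treats the coefficients of $V_{g,1}(L)$ that contain a fixed power of $\kappa_1$. In all degrees, [W+] determines the ratios of adjacent coefficients, with error $O(g^{-1/8})$.
* **Predictions.** Saad, Shenker and Stanford [SSS, §5.6] used a matrix integral to predict the asymptotics of $V_{g,1}(L)$, including when $L$ is comparable to $g$. This prediction and those of [EGGLS] rest on unproved resurgence assumptions.

The formula expressing κ classes through ψ classes is an alternating sum, and its cancellation can be exponentially large. So the results for pure ψ classes do not transfer directly.

### New results

Let $s_1,s_2,\dots$ be variables with $\deg s_a=a$, and let $c_j$ be the degree $j$ part of $\exp(-\sum_a s_a)$. Write $\partial_a=\partial/\partial s_a$ and $\partial_\lambda=\prod_j\partial_{\lambda_j}$. Define
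$$\phi_k=\sum_{j\ge0}\frac{c_j}{(2j+2k+1)!!}\qquad(k\ge 0).$$
For $|\mathbf d|+|\lambda|=3g-3+n$, put
$$\langle\tau_{\mathbf d}\kappa_\lambda\rangle^\circ_g=\frac{(\chi-1)!}{\pi\,4^g\prod_i(2d_i+1)!!}\;\partial_\lambda\big(\phi_1^{-\chi}\big)\Big|_{s=0}.$$

This is the main term unless many $d_i$ are zero. To cover that case too, define, for $g\ge 2$ and a series $f(u)$ with a simple formal zero $u_0$,
$$\mathcal F_g[f]=\frac{(2g-3)!}{\pi\,4^g}\,[x^{3g-3}]\Big(\sum_{k\ge0}\frac{f^{(k+1)}(u_0)}{(2k+3)!!}\,x^k\Big)^{2-2g}.$$
We apply this to
$$f_{s,t}(u)=\sum_{j\ge0}\frac{c_j\,u^{j+1}}{(j+1)!}-\sum_{k\ge0}\frac{t_k\,u^k}{k!},$$
where $u_0$ is the unique zero divisible by $t_0$. Put
$$\langle\tau_{\mathbf d}\kappa_\lambda\rangle_g^\star=\partial_\lambda\,\partial_{t_{d_1}}\cdots\partial_{t_{d_n}}\mathcal F_g[f_{s,t}]\Big|_{s=t=0}.$$

**Theorem 1.** There is an absolute constant $C$ with the following property. For all $g\ge2$, $n\ge0$ and all $\mathbf d,\lambda$ with $|\mathbf d|+|\lambda|=3g-3+n$, the number $\langle\tau_{\mathbf d}\kappa_\lambda\rangle^\star_g$ is positive and
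$$\left|\frac{\langle\tau_{\mathbf d}\kappa_\lambda\rangle_g}{\langle\tau_{\mathbf d}\kappa_\lambda\rangle_g^\star}-1\right|\le\frac Cg .$$
If $\mathbf d$ has $p$ zero entries, then
$$1-\frac{p^2}g\le\frac{\langle\tau_{\mathbf d}\kappa_\lambda\rangle^\star_g}{\langle\tau_{\mathbf d}\kappa_\lambda\rangle_g^\circ}\le1+\frac2g,$$
and this ratio equals $1$ when $p=0$.

For volumes, let $J_1$ and $I_0$ be the usual Bessel functions, and put
$$V^\star_{g,n}(\mathbf L)=[\epsilon_1\cdots\epsilon_n]\;\mathcal F_g\Big[\frac{\sqrt{2u}}{2\pi}J_1\big(2\pi\sqrt{2u}\big)-\sum_{i=1}^n\epsilon_i\,I_0\big(L_i\sqrt{2u}\big)\Big],$$
$$V^\circ_{g,n}(\mathbf L)=\frac{(\chi-1)!}{4\pi}\operatorname*{Res}_{z=0}\frac{dz}{z\,A(z)^{\chi}}\prod_{i=1}^n\frac{2\sinh L_iz}{L_i},\qquad A(z)=\frac{\sin2\pi z-2\pi z\cos2\pi z}{4\pi^3}.$$

**Theorem 2.** There is an absolute constant $C$ such that, for all $g\ge2$, $n\ge0$ and $\mathbf L\in[0,\infty)^n$,
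$$\left|\frac{V_{g,n}(\mathbf L)}{V^\star_{g,n}(\mathbf L)}-1\right|\le\frac Cg,\qquad\quad 1-\frac{C(1+n^2)}g\le\frac{V_{g,n}(\mathbf L)}{V^\circ_{g,n}(\mathbf L)}\le1+\frac Cg .$$
The same bounds hold for each coefficient of these polynomials in $\mathbf L$. In particular, uniformly in $L\ge0$,
$$V_{g,1}(L)=\frac{(2g-2)!}{2\pi L}\operatorname*{Res}_{z=0}\frac{\sinh (Lz)\,dz}{z\,A(z)^{2g-1}}\;\big(1+O(1/g)\big).$$

The last formula is the prediction of [SSS], in our normalization. For lengths of order $g$, the residue has an elementary evaluation.

**Corollary 3.** Fix $n$ and $\ell_0$, and suppose that $\ell=\sum_i L_i/\chi\le\ell_0$. Let $z_*\in(0,\frac12]$ be the solution of $A'(z_*)=\ell A(z_*)$, and put $v=-(\log A)''(z_*)$. Then
$$V_{g,n}(\mathbf L)=\frac{(\chi-1)!\;A(z_*)^{-\chi}}{2\pi z_*\sqrt{2\pi\chi v}}\prod_{i=1}^n\frac{2\sinh L_iz_*}{L_i}\;\big(1+O_{n,\ell_0}(1/g)\big).$$
On a Weil–Petersson random surface with these boundary lengths, the expected number of nonseparating simple closed geodesics with length in a fixed interval $[y_1,y_2]$ is
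$$\int_{y_1}^{y_2}\frac{\cosh(2z_*y)-1}{y}\,dy+O(1/g).$$

Thus long boundaries rescale the Mirzakhani–Petri density [MP], which is the case $z_*=\frac12$. At $\mathbf L=\mathbf 0$ we have $A(z_*)=1/(4\pi^2)$ and $v=4\pi^2$, and we recover Zograf's constant $1/\sqrt\pi$.

The case $\lambda=\emptyset$ of Theorem 1 follows from [GYZ] and the string equation. For cusps alone, [W+] gives higher order terms, which we do not. What is new is that arbitrary κ monomials, arbitrarily many boundaries and arbitrary lengths are all allowed, with one error bound. Its order $1/g$ is sharp, by (13) below.

### Method and inputs

Liu and Xu [LX1] derived Mirzakhani's recursion in two steps (see also [MS]). They inserted the κ-to-ψ formula into the Witten–Kontsevich theorem, and they solved the resulting triangular system with a reciprocal power series.

We use this inversion to remove a prescribed κ class. The kernel is a quotient $\phi_{a+1}/\phi_0$, which we show has nonnegative coefficients. The main term solves the linear part of the resulting recursion exactly, so the recursion defines a Markov chain. The central estimate, Lemma 7, bounds the error in a step by the κ-degree that the step removes.

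The random walk view of the pure ψ recursion is due to Aggarwal [Ag]. We use it in the form developed in [GNYZ, GYZ]. Positive kernels along one-parameter families are used in [W+, LX3]. The quantities $f^{(k)}(u_0)$ are essentially the variables of Itzykson and Zuber [IZ].

Theorem 1 relies only on the following two classical facts. Unstable brackets are zero.

**(WK)** [Wi, Ko, DVV] The string and dilaton equations hold, and $\langle\tau_{3g-2}\rangle_g=1/(24^gg!)$. For $g,k\ge2$, the numbers $W_g(\mathbf d)=\prod_i(2d_i+1)!!\,\langle\tau_{\mathbf d}\rangle_g$ satisfy $W_g(k,\mathbf e)=Q_k(\mathbf e)$, where
$$\begin{aligned}Q_k(\mathbf e)={}&\sum_i(2e_i+1)\,W_g(e_1,\dots,e_i+k-1,\dots)+\frac12\sum_{\alpha+\beta=k-2}W_{g-1}(\alpha,\beta,\mathbf e)\\&+\frac12\sum_{\alpha+\beta=k-2}\ \sum_{h,\,I}W_h(\alpha,\mathbf e_I)\,W_{g-h}(\beta,\mathbf e_{I^c}).\end{aligned}\tag{2}$$
Here $0\le h\le g$, and $I$ runs over the subsets of the index set of $\mathbf e$.

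**(KMZ)** [KMZ; LX1, Theorem 3.8] For $2g-2+n>0$,
$$\Big\langle\tau_{\mathbf d}\exp\Big(\sum_a s_a\kappa_a\Big)\Big\rangle_g=\Big\langle\tau_{\mathbf d}\exp\Big(-\sum_{j\ge1}c_j\tau_{j+1}\Big)\Big\rangle_g .$$

In Sections 2–5, the letters $c,C$ and all implied constants are positive and absolute.

## 2. Positive power series

For a series $P$ in $s$, let $[P]_j$ be its degree $j$ part, which is zero for $j<0$. Let $[s^\lambda]P$ be the coefficient of $\prod_j s_{\lambda_j}$. Write $P\succeq P'$ if $P-P'$ has nonnegative coefficients. Let $D=\sum_a as_a\partial_a$ be the degree operator.

From $\partial_ac_j=-c_{j-a}$ and the definition of $\phi_k$ we get
$$\partial_a\phi_k=-\phi_{k+a},\qquad \phi_k=(2D+2k+3)\,\phi_{k+1}.\tag{3}$$
Put $\Lambda=-\log(3\phi_1)$, which has no constant term. For $N\ge1$ put
$$E_N=(N-1)!\,\phi_1^{-N}=(N-1)!\,3^Ne^{N\Lambda}.$$
Then (3) gives, for $a\ge1$,
$$\phi_0E_{N+1}=(3N-2D)E_N,\qquad \phi_1E_{N+1}=NE_N,\qquad\phi_{a+1}E_{N+1}=\partial_aE_N.\tag{4}$$

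**Lemma 4.**

(a) $\phi_l/\phi_k\succeq0$ for all $l\ge k\ge0$.

(b) $\Lambda\succeq 0$, every coefficient of $E_N$ is strictly positive, and $E_{N+1}\succeq3NE_N$.

(c) Let $T=3\phi_1/\phi_0$ and $\rho=\phi_{a+1}/\phi_0$ with $a\ge1$. Then $\rho+D\rho\succeq\rho\, T$.

*Proof.* (a) Put $r_k=\phi_{k+1}/\phi_k$. By (3),
$$r_k=\Big(2k+3-2\sum_{a\ge1}a\,s_a\,r_{k+1}\cdots r_{k+a}\Big)^{-1}.$$
This is a branched form of the classical continued fraction for ratios of Bessel functions. Expanding the right side expresses $[r_k]_j$, with nonnegative coefficients, through the parts of degree less than $j$ of the other $r_l$. Induction on $j$, for all $k$ at once, gives $r_k\succeq0$. Finally $\phi_l/\phi_k=r_k\cdots r_{l-1}$.

(b) We have $\partial_a\Lambda=\phi_{a+1}/\phi_1\succeq0$, and its constant term is positive. So $\Lambda\succeq0$, and all its linear coefficients are positive. The claims follow from the formula for $E_N$ and from $E_{N+1}=3Ne^\Lambda E_N$.

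(c) By (3), $T=1/(1-\Theta)$ with $\Theta=\frac23D\Lambda\succeq0$. Since $\Theta$ has no constant term, $D\Theta\succeq\Theta$. Hence
$$DT=T^2D\Theta\succeq T^2\Theta=T(T-1).$$
Now $\rho=PT$ with $P=\phi_{a+1}/(3\phi_1)\succeq0$. Therefore $D\rho\succeq P\,DT\succeq\rho\,(T-1)$. ∎

## 3. Forgetting marked points

A *state* is a triple $\sigma=(g,\mathbf d,\lambda)$ with $g\ge1$, $\chi>0$ and $|\lambda|=m$, where
$$m=3g-3+n-|\mathbf d|,\qquad\text{equivalently}\qquad\sum_i(2d_i+1)=3\chi-2m.\tag{5}$$
A state is *primitive* if all $d_i\ge2$; we allow $n=0$. A primitive state satisfies
$$n+m\le3g-3,\qquad 2g-2\le\chi\le5g-5 .$$

Put
$$R(\sigma)=\frac{\langle\tau_{\mathbf d}\kappa_\lambda\rangle_g}{\langle\tau_{\mathbf d}\kappa_\lambda\rangle_g^\circ},\qquad R^\star(\sigma)=\frac{\langle\tau_{\mathbf d}\kappa_\lambda\rangle^\star_g}{\langle\tau_{\mathbf d}\kappa_\lambda\rangle_g^\circ}\quad(\text{the latter for }g\ge2).$$
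The denominators are positive by Lemma 4(b).

When $t_0=0$ we have $u_0=0$ and $f_{s,t}^{(k+1)}(0)=c_k-t_{k+1}$. Differentiating $\mathcal F_g$ then shows that **$R^\star(\sigma)=1$ whenever $\mathbf d$ has no zero entry.**

**Lemma 5.** Let $\sigma$ be a state of genus $g\ge2$ with $p$ entries equal to $0$ and $q$ entries equal to $1$. There are weights $w(\sigma')\ge0$ on the primitive states $\sigma'$ of genus $g$ such that
$$R(\sigma)=\sum_{\sigma'}w(\sigma')R(\sigma'),\qquad R^\star(\sigma)=\sum_{\sigma'}w(\sigma')>0,\qquad1-\frac{p^2}g\le\sum_{\sigma'}w(\sigma')\le1+\frac2g .$$
The weights are supported on states with $m'\le m$ and $n-2p-q\le n'\le n$.

*Proof.* Fix $g$. For any list $\mathbf d$, let $\chi$ and $m$ be as in (5), and put $\gamma=\big(\pi4^g\prod_i(2d_i+1)!!\big)^{-1}$. The generating series of the three brackets are
$$B(\mathbf d)=\big\langle\tau_{\mathbf d}\,e^{\sum s_a\kappa_a}\big\rangle_g,\qquad B^\star(\mathbf d)=\partial_{t_{d_1}}\cdots\partial_{t_{d_n}}\mathcal F_g[f_{s,t}]\big|_{t=0},\qquad B^\circ(\mathbf d)=\gamma\,[E_\chi]_m .$$
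For any such family define
$$K_0B(\mathbf d)=\sum_{i:\,d_i>0}B(\dots,d_i-1,\dots),\qquad K_1B(\mathbf d)=\chi B(\mathbf d),\qquad K_kB(\mathbf d)=\partial_{k-1}B(\mathbf d)\quad(k\ge2).$$

*Step 1: both $B$ and $B^\star$ satisfy*
$$\sum_{j\ge0}c_j\,B(k+j,\mathbf d)=K_kB(\mathbf d)\qquad(k\ge0).\tag{6}$$
For $B$, apply to (KMZ) the string equation if $k=0$, the dilaton equation if $k=1$, and the chain rule if $k\ge2$.

For $B^\star$, let $\mathcal D_k=\sum_jc_j\partial_{t_{k+j}}$ and $f=f_{s,t}$. Then
$$\Big(\mathcal D_0-\sum_it_{i+1}\partial_{t_i}\Big)f=-f',\qquad\Big(\mathcal D_1-\sum_it_i\partial_{t_i}\Big)f=-f,\qquad(\mathcal D_k-\partial_{k-1})f=0\quad(k\ge2).$$
The functional $\mathcal F_g[f]$ is invariant under translation of $u$ and homogeneous of degree $2-2g$ in $f$. This gives (6) for $B^\star$.

*Step 2: inversion.* Let $\bar c_j=[\exp\sum_a s_a]_j\succeq0$. The series $\sum \bar c_j$ is the reciprocal of $\sum c_j$, so (6) gives
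$$B(k,\mathbf d)=\sum_{j\ge0}\bar c_j\,K_{k+j}B(\mathbf d),\tag{7}$$
and likewise for $B^\star$. All coefficients in this relation are nonnegative. By induction on $n$, it also shows that $B^\star(\mathbf d)$ is homogeneous of degree $m$.

*Step 3: the defect of $B^\circ$.* For $B^\circ$, the left side of (6) equals $\gamma[\phi_kE_{\chi+1}]_{m+1-k}$. By (4), equation (6) therefore holds for $k\ge1$.

For $k=0$ the left side is $\gamma(3\chi-2m-2)[E_\chi]_{m+1}$. By (5), the right side is $\gamma(3\chi-2m-p')[E_\chi]_{m+1}$, where $p'$ is the number of zeros in $\mathbf d$. Hence
$$\sum_{j\ge0}\bar c_j\,K_{k+j}B^\circ(\mathbf d)=B^\circ(k,\mathbf d)+\delta_{k0}\,(2-p')\,\gamma\,[E_\chi]_{m+1}.$$
By Lemma 4(b), $0\preceq\gamma[E_\chi]_{m+1}\preceq B^\circ(0,\mathbf d)/(3\chi)$.

Take a coefficient of (7) and divide it by the corresponding coefficient of $B^\circ(k,\mathbf d)$. This writes a value of $R$ as a nonnegative combination of values of $R$ at states with one point fewer. The same combination works for $R^\star$. Its total weight is $1$ if $k\ge1$. If $k=0$, its total weight lies between $1$ and $1+(2-p')/(3\chi)$, and it is positive because $\chi\ge p'$.

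*Step 4: iteration.* Remove an entry $1$ if there is one, and otherwise remove an entry $0$. Repeat until the state is primitive.

No step increases $m$, and each step lowers $2p+q$ by at least one. No zero is ever created. So along each branch a zero is removed exactly once for each $p'=p-1,\dots,0$. Since $\chi\ge g$ throughout, the total weight is at most $(1+\frac2{3g})(1+\frac1{3g})\le1+\frac2g$. It is at least $1-\sum_{p'<p}\frac{p'}{3g}\ge1-\frac{p^2}g$. Finally, $R^\star=1$ on primitive states. ∎

By Lemma 5, Theorem 1 follows from the next statement, which we prove in Sections 4 and 5.

**Proposition 6.** For every primitive state $\sigma$ of genus $g\ge2$ we have $|R(\sigma)-1|\le C/g$.

## 4. A Markov chain that removes κ classes

### The recursion

From now on let
$$W_g(\mathbf d)=\prod_i(2d_i+1)!!\,\big\langle\tau_{\mathbf d}\,e^{\sum s_a\kappa_a}\big\rangle_g,$$
and define $Q_k(\mathbf e)$ by (2) with these series.

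Apply (WK) to the right side of (KMZ). The terms in which $\tau_k$ merges with an inserted $\tau_{j+1}$ contribute $-c_jW_g(k+j,\mathbf e)/(2j+1)!!$. Moving them to the left gives [LX1, Theorem 3.4]:
$$\sum_{j\ge0}[\phi_0]_j\,W_g(k+j,\mathbf e)=Q_k(\mathbf e)\qquad(k\ge2).$$
Inverting as in [LX1], we obtain
$$W_g(k,\mathbf e)=\sum_{j\ge0}[1/\phi_0]_j\,Q_{k+j}(\mathbf e).\tag{8}$$
Equation (6) with $k=a+1$ reads $\partial_aW_g(\mathbf e)=\sum_j[\phi_{a+1}]_jW_g(a+1+j,\mathbf e)$. Combining it with (8) gives
$$\partial_aW_g(\mathbf e)=\sum_{j\ge0}[\phi_{a+1}/\phi_0]_j\,Q_{a+1+j}(\mathbf e).\tag{9}$$

### One step

Call the state $(g,(3g-2),\emptyset)$ *terminal*. Let $\sigma=(g,\mathbf d,\lambda)$ be primitive and not terminal, with $g\ge3$. There are two cases.

* **κ-step** ($m\ge1$). Choose a part $a$ of $\lambda$. Put $\mathbf e=\mathbf d$, $k=a+1$, $\mu=\lambda\setminus\{a\}$, $\rho=\phi_{a+1}/\phi_0$ and $N=\chi$. We use (9).
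* **ψ-step** ($m=0$, so $n\ge2$). Write $\mathbf d=(k,\mathbf e)$, where $k$ is a smallest entry. Put $\mu=\emptyset$, $\rho=1/\phi_0$ and $N=\chi-1$. We use (8).

In both cases $N$ equals $2g-2$ plus the length of $\mathbf e$. Put
$$H=\phi_0E_{N+1}=(3N-2D)E_N,\qquad Z=[s^\mu](\rho H).$$
In a κ-step, $\rho H=\partial_aE_\chi$ by (4). In a ψ-step, $\rho H=E_\chi$. So $Z>0$, and taking the coefficient of $s^\mu$ in (9) or (8) gives
$$R(\sigma)=\frac{\pi4^g}{Z}\sum_{\tilde\lambda\subseteq\mu}[s^{\mu\setminus\tilde\lambda}]\rho\;\cdot\;[s^{\tilde\lambda}]Q_{\tilde k}(\mathbf e).\tag{10}$$
The sum is over sub-multisets $\tilde\lambda$ of $\mu$. Here $\tilde m=|\tilde\lambda|$ and $\tilde k=k+|\mu|-\tilde m\ge2$. By (5),
$$\Delta:=3N-2\tilde m=\sum_i(2e_i+1)+2(\tilde k-1)>0 .$$

We now define a random state $\tilde\sigma$. First choose $\tilde\lambda\subseteq\mu$ with probability
$$\frac1Z\,[s^{\mu\setminus\tilde\lambda}]\rho\cdot[s^{\tilde\lambda}]H=\frac\Delta Z\,[s^{\mu\setminus\tilde\lambda}]\rho\cdot[s^{\tilde\lambda}]E_N .$$
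These numbers are nonnegative by Lemma 4, and their sum is $1$. Given $\tilde\lambda$, let $\tilde\sigma$ be

* $(g,(e_1,\dots,e_i+\tilde k-1,\dots),\tilde\lambda)$ with probability $(2e_i+1)/\Delta$, for each $i$;
* $(g-1,(\alpha,\beta,\mathbf e),\tilde\lambda)$ with probability $2/\Delta$, for each of the $\tilde k-1$ pairs with $\alpha+\beta=\tilde k-2$.

Each of these states has $\tilde\chi=N$. So the corresponding coefficient of $W$ is $R(\tilde\sigma)\,[s^{\tilde\lambda}]E_N/(\pi4^{\tilde g})$. Let $Q^{\rm sep}$ denote the second line of (2). Then (10) becomes the exact identity
$$R(\sigma)=\mathbb E\,R(\tilde\sigma)+\mathbb E\left[\frac1\Delta\cdot\frac{\pi4^g\,[s^{\tilde\lambda}]Q^{\rm sep}_{\tilde k}(\mathbf e)}{[s^{\tilde\lambda}]E_N}\right].\tag{11}$$

The quantity $\Delta$ can be much smaller than $g$. The next lemma shows that when this is likely, the step removes a large κ-degree. Put $\eta=\mathbb E[m-\tilde m]$ in a κ-step, and $\eta=1$ in a ψ-step.

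**Lemma 7.** $\mathbb E[3N/\Delta]\le\eta$.

*Proof.* In a ψ-step, $\Delta=3N$. In a κ-step, (4) gives $TH=3NE_N$. Also $[s^{\tilde\lambda}]H>0$ for all $\tilde\lambda\subseteq\mu$. So Lemma 4(c) gives
$$Z\,\mathbb E[3N/\Delta]=[s^\mu](\rho TH)\le[s^\mu]\big((\rho+D\rho)H\big)=Z\,\mathbb E\big[1+|\mu|-\tilde m\big].$$
Finally, $1+|\mu|\le a+|\mu|=m$. ∎

If $\tilde\sigma$ is primitive, put $\sigma'=\tilde\sigma$. Otherwise call the step *exceptional*. In that case choose a primitive state $\sigma'$ with probability proportional to the weights that Lemma 5 attaches to $\tilde\sigma$.

In an exceptional step, $\tilde\sigma$ has genus $g-1$ and $\min(\alpha,\beta)\le1$. At most four pairs $(\alpha,\beta)$ have this property. Hence
$$\mathbb P(\text{exceptional})\le\mathbb E[8/\Delta]\le C\eta/g.\tag{12}$$
In all cases, $(g',m',n')$ is lexicographically smaller than $(g,m,n)$.

### The error in one step

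Consider the states of genus at most $h$ in which at most two of the $d_i$ are less than $2$. There are finitely many, because $\sum_i(d_i-1)+m\le3h-3$. Let $M_h$ be the maximum of $1$ and of $|R|$ over these states. For $g\ge2$ put
$$\Sigma_g=\sum_{1\le h\le g/2}4^{-h}M_hM_{g-h}.$$
Both sequences are nondecreasing, and $\Sigma_g\ge M_{g-1}/4\ge1/4$. We do not yet know that they are bounded.

**Lemma 8.** $|R(\sigma)-\mathbb E\,R(\sigma')|\le C\,\Sigma_g\,\eta/g^2$.

*Proof.* We first bound the last term of (11). Since all $e_i\ge2$, every genus zero factor in $Q^{\rm sep}$ vanishes for dimension reasons.

Fix $1\le h\le g-1$ and $I$. Put $N_1=2h-1+|I|$ and $N_2=N-N_1$. Different values of $\alpha$ give different degrees of $W_h(\alpha,\mathbf e_I)$. Therefore
$$\Big|[s^{\tilde\lambda}]\sum_{\alpha+\beta=\tilde k-2}W_h(\alpha,\mathbf e_I)W_{g-h}(\beta,\mathbf e_{I^c})\Big|\le\frac{M_hM_{g-h}}{\pi^24^g}\,[s^{\tilde\lambda}]\big(E_{N_1}E_{N_2}\big).$$
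By the beta integral, $E_{N_1}E_{N_2}=E_N\int_0^1y^{N_1-1}(1-y)^{N_2-1}dy$. Summing over $I$ with the binomial theorem gives
$$\sum_IE_{N_1}E_{N_2}=E_N\int_0^1y^{2h-2}(1-y)^{2g-2h-2}\,dy=\frac{E_N}{(2g-3)\binom{2g-4}{2h-2}}.$$
For $h\le g/2$ the binomial coefficient is at least $4^{h-1}$. Using the symmetry $h\leftrightarrow g-h$, we see that the last term of (11) has absolute value at most $C\,\mathbb E[1/\Delta]\,\Sigma_g/g$. By Lemma 7 this is at most $C\Sigma_g\eta/g^2$.

It remains to replace $\tilde\sigma$ by $\sigma'$. In an exceptional step, $\tilde\sigma$ has at most two zeros, so the weights of Lemma 5 sum to $1+O(1/g)$. Thus
$$\big|R(\tilde\sigma)-\mathbb E[R(\sigma')\mid\tilde\sigma]\big|\le CM_{g-1}/g .$$
By (12), exceptional steps contribute at most $CM_{g-1}\eta/g^2\le 4C\Sigma_g\eta/g^2$. ∎

## 5. Proof of Proposition 6

### A Lyapunov function

Put $\nu=n$ if $n\ge2$, and $\nu=0$ if $n\le1$. Define
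$$U(\sigma)=\frac1\chi\exp\Big(\frac{8(\nu+4m)}{\chi}\Big).$$
A primitive state satisfies $\nu+4m\le6\chi$. So $c/g\le U(\sigma)\le C/g$ on primitive states.

**Lemma 9.** There is an absolute constant $g_0\ge3$ such that every nonterminal primitive state of genus $g\ge g_0$ satisfies
$$\mathbb E\,U(\sigma')\le U(\sigma)-c\,\eta/g^2 .$$

*Proof.* In an exceptional step, Lemma 5 shows that passing from $\tilde\sigma$ to $\sigma'$ lowers $\chi$ by at most $4$ and does not increase $\nu+4m$. Hence $U(\sigma')\le U(\tilde\sigma)+C/g^2$. By (12),
$$\mathbb E\,U(\sigma')\le\mathbb E\,U(\tilde\sigma)+C\eta/g^3 .$$
So it suffices to prove the lemma with $\tilde\sigma$ in place of $\sigma'$.

*κ-step.* Here $\tilde\chi=\chi$, $\tilde\nu\le\nu+3$ and $m-\tilde m\ge1$. So $\nu+4m$ drops by at least $m-\tilde m$. Since $(m-\tilde m)/\chi\le3/2$,
$$U(\tilde\sigma)\le U(\sigma)\,e^{-8(m-\tilde m)/\chi}\le U(\sigma)\Big(1-c\,\frac{m-\tilde m}\chi\Big).$$
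Taking expectations gives the claim.

*ψ-step.* Here $\tilde\chi=\chi-1$, $\tilde m=m=0$ and $2\le n\le3\chi/5$. Put $\xi=\tilde\nu-\nu$, so that $|\xi|\le2$. Then
$$\frac{U(\tilde\sigma)}{U(\sigma)}=1+\frac{1+8(\xi+n/\chi)}{\chi}+O(\chi^{-2}).$$
The number of points rises by one with probability $2(k-1)/(3N)$, and otherwise falls by one. Since $k$ is a smallest entry, $k-1\le(3g-3)/n$. So the probability of a rise is at most $1/n$.

It follows that $\mathbb E\xi\le-\frac12$ if $n=2$, and $\mathbb E\xi\le-1+2/n$ if $n\ge3$. The function $-1+2/n+n/\chi$ is convex in $n$. For $\chi\ge36$ it is at most $-\frac14$ at both $n=3$ and $n=3\chi/5$. Thus $\mathbb E\xi+n/\chi\le-\frac14$ in all cases once $\chi\ge36$, and
$$\mathbb E\,U(\tilde\sigma)\le U(\sigma)\big(1-\chi^{-1}+O(\chi^{-2})\big).\qquad∎$$

### Summing the errors

For a terminal state, (WK) and Stirling's formula give
$$R=\frac{3\pi\,(6g-3)!!}{54^g\,g!\,(2g-2)!}=1-\frac{17}{36g}+O(g^{-2}).\tag{13}$$

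We claim that, for a sufficiently large absolute constant $C_1$, every primitive state of genus $g\ge2$ satisfies
$$|R(\sigma)-1|\le C_1\,\Sigma_g\,U(\sigma).\tag{14}$$
Recall that $\Sigma_g\ge1/4$ and $U\ge c/g$. So for large $C_1$, (14) holds for all terminal states, by (13), and for the finitely many primitive states with $g<g_0$.

For the other states we use lexicographic induction on $(g,m,n)$. Since $\Sigma_g$ is nondecreasing, Lemmas 8 and 9 give
$$|R(\sigma)-1|\le C_1\Sigma_g\,\mathbb E\,U(\sigma')+\frac{C\Sigma_g\eta}{g^2}\le C_1\Sigma_g\,U(\sigma)-(cC_1-C)\frac{\Sigma_g\eta}{g^2}.$$
Taking $C_1\ge C/c$ proves (14).

### Boundedness of $M_g$

By (14) and Lemma 5, for all $g\ge2$,
$$M_g\le\max\Big(M_{g-1},\;2+\frac Cg\,\Sigma_g\Big).\tag{15}$$
In particular $M_g\le C\sum_{h=1}^{g-1}M_hM_{g-h}$. Comparison with the Catalan recursion gives $M_g=O(b^g)$ for some $b\ge1$.

Suppose that $M_g\le C_b\,b^g$ for all $g$, where $b\ge1$. Put $b'=\max(1,b/2)$ and $y_g=M_g/(b')^g$. Since $b/(4b')\le1/2$,
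$$\frac{\Sigma_g}{(b')^g}\le C_b\sum_{1\le h\le g/2}2^{-h}\,y_{g-h}\le C_b\max_{h<g}y_h .$$
For large $g$, (15) now gives
$$y_g\le\max\Big(y_{g-1},\;2+\tfrac12\max_{h<g}y_h\Big).$$
So the sequence $y_g$ is bounded, that is, $M_g=O((b')^g)$.

After finitely many repetitions we reach $b'=1$. Hence $M_g$ is bounded, and so is $\Sigma_g$. Now (14) gives $|R(\sigma)-1|\le C/g$. This proves Proposition 6, and with it Theorem 1. ∎

## 6. Volumes

**Proof of Theorem 2.** By (1),
$$V_{g,n}(\mathbf L)=\sum_{|\mathbf d|+m=3g-3+n}\frac{(2\pi^2)^m}{m!}\,\langle\tau_{\mathbf d}\kappa_1^m\rangle_g\prod_i\frac{L_i^{2d_i}}{2^{d_i}d_i!}.$$
All weights in this sum are nonnegative, and each $\mathbf d$ has at most $n$ zeros. By Theorem 1, it suffices to check that replacing the bracket by $\langle\cdot\rangle^\star$ or $\langle\cdot\rangle^\circ$ gives $V^\star$ or $V^\circ$ respectively.

For $V^\star$, the sum is the coefficient of $\epsilon_1\cdots\epsilon_n$ in $\mathcal F_g[f_{s,t}]$ at
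$$s=(2\pi^2,0,0,\dots),\qquad t_k=\sum_i\epsilon_i\frac{(L_i^2/2)^k}{k!}.$$
At these values $c_j=(-2\pi^2)^j/j!$, and $f_{s,t}$ is the Bessel series in the definition of $V^\star$.

For $V^\circ$, put $s=(2\pi^2z^2,0,0,\dots)$. Then $\phi_1=A(z)/(2z^3)$. Since $2^dd!\,(2d+1)!!=(2d+1)!$, the sum equals
$$\frac{(\chi-1)!}{\pi4^g}\,[z^{6g-6+2n}]\;\Big(\frac{2z^3}{A(z)}\Big)^{\chi}\prod_i\frac{\sinh L_iz}{L_iz}.$$
This is $V^\circ_{g,n}(\mathbf L)$, because $3\chi=6g-6+3n$ and $2^\chi/4^g=2^n/4$. ∎

**Proof of Corollary 3.** The product formula for the Bessel function $J_{3/2}$ gives
$$A(z)=\tfrac23z^3\prod_j\big(1-z^2/\zeta_j^2\big),$$
where the $\zeta_j$ are real and larger than $\frac12$. Also $A'(z)=z\sin(2\pi z)/\pi$. So $A'/A$ has negative derivative on $(0,\frac12]$ and decreases there from $+\infty$ to $0$. Hence $z_*$ is well defined, $v>0$, and $z_*$ stays in a compact subset of $(0,\frac12]$.

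Compute the residue in $V^\circ$ on the circle $z=z_*e^{i\theta}$. The integrand is invariant under $z\mapsto-z$, so the integral is twice the integral over $|\theta|\le\pi/2$. Write
$$\frac{2\sinh Lz}L=e^{Lz}a_L(z),\qquad a_L(z)=\frac{1-e^{-2Lz}}L .$$
On the half-disc $|z|\le1$, $\operatorname{Re}z\ge0$, we have $|a_L(z)|\le2\min(1,1/L)$. Also $a_L(z_*)\ge c(\ell_0)\min(1,1/L)$. So the amplitude $\prod_ia_{L_i}(z)/a_{L_i}(z_*)$ is holomorphic and bounded on the half-disc, uniformly in $\mathbf L$.

The remaining factor is $\big(e^{\ell z}/A(z)\big)^\chi$. By the product formula, the modulus of $e^{\ell z}/A(z)$ on the half-circle has its only maximum at $\theta=0$. At that point its logarithm has first $\theta$-derivative $0$ and second $\theta$-derivative $-z_*^2v$. Laplace's method therefore applies uniformly for $\ell\in[0,\ell_0]$, and the residue equals
$$\frac{2\,A(z_*)^{-\chi}}{z_*\sqrt{2\pi\chi v}}\prod_i\frac{2\sinh L_iz_*}{L_i}\,\big(1+O(1/g)\big).$$
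Together with Theorem 2, this proves the first formula.

By Mirzakhani's integration formula [Mi1], for $g\ge3$ the expected number of geodesics in the statement is
$$\frac12\int_{y_1}^{y_2}\frac{V_{g-1,n+2}(\mathbf L,y,y)}{V_{g,n}(\mathbf L)}\,y\,dy .$$
The two volumes have the same $\chi$. Apply the argument above to the numerator, on the same circle, with $(2\sinh (yz)/y)^2$ included in the amplitude. The ratio of volumes is then $(2\sinh(yz_*)/y)^2\,(1+O(1/g))$, uniformly for $y\le y_2$. The second formula follows. ∎
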